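\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}

\title{Stability of syzygy sheaves and applications to flips and flops as moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

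\begin{document}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be smooth complex projective varieties of dimension at least three, with $H^1(\cO)=0$, which are connected by flips, flops and inverse flips. We show that, for any polarization of $X$, the variety $Y$ is a connected component of a moduli space of stable sheaves on $X$. This component is fine and consists of $\mu$-stable vector bundles. In particular birational Calabi--Yau manifolds, and birational projective hyperk\"ahler manifolds, are moduli spaces of bundles on each other in every dimension at least three. For Calabi--Yau threefolds the universal bundle can be chosen to give a derived equivalence. The proof rests on a stability theorem for syzygy sheaves in which the polarization is allowed to move.
\end{abstract}

\tableofcontents

\section{Introduction}

Bridgeland \cite{Bri} discovered that the flop of a smooth projective threefold $X$ is a fine moduli space of certain complexes on $X$, and that the universal complex gives an equivalence of derived categories. Bondal--Orlov \cite{BO} and Kawamata \cite{Kaw1} conjecture that birational smooth minimal models $X$ and $Y$ are derived equivalent in every dimension. This predicts a positive answer to the following problem.
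\begin{quote}
\emph{If $Y$ is obtained from $X$ by flops, is $Y$ a moduli space of objects on $X$?}
\end{quote}
The prediction is stated in \cite[\S 4.1]{Rou}, where the same approach is suggested for flips. The difficulty of extending Bridgeland's method beyond dimension three is discussed in \cite{Bri2}. Toda \cite[Question 1.1]{Tod} asks a related question about the steps of the minimal model program and Bridgeland stability.

The answer is positive whenever one has a fully faithful functor $D(Y)\to D(X)$ between the bounded derived categories. This covers threefold flops \cite{Bri,Che}, a class of flops with one-dimensional fibres \cite{VdB}, special maps such as standard flips and Mukai flops \cite{BO,Kaw1}, and hyperk\"ahler manifolds of $K3^{[n]}$-type \cite{MSYZ}. To our knowledge the problem was open for general Calabi--Yau manifolds in each dimension $n\geq 4$. In dimension three the objects used in \cite{Bri} are complexes, or sheaves with torsion, rather than stable sheaves. We solve the problem in all dimensions $n\geq3$ for smooth varieties with $H^1(\cO)=0$, and we do so with $\mu$-stable vector bundles.

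The paper contains one stability theorem and two applications of it.

The stability theorem is Theorem \ref{stab}. For a globally generated sheaf $E$, let $M_E$ be the kernel of $H^0(E)\otimes\cO\to E$. Let $L$ be very ample, and let $a$ and $b$ be curve classes near $L^{n-1}$, of the same $L$-degree, with
\[
a+(n-1)b=nL^{n-1}.
\]
If $E$ is slope stable for $b$, then $M_{E(mL)}$ is slope stable for $a$ when $m\gg0$. The meaning of ``near'' does not depend on $E$ or on its rank. Hence we can iterate the construction and move the polarization along a path, even across the wall of a flop. Stability of syzygy sheaves was proved by Butler \cite{But} on curves, by Ein--Lazarsfeld--Mustopa \cite{ELM} for line bundles on surfaces, by Rekuski \cite{Rek} in rank one, and by Mondal on surfaces \cite{Mon} and for Ulrich bundles \cite{Mon2}. We take from \cite{But,Rek} the idea of testing a subsheaf by counting sections of an associated globally generated sheaf.

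The first application is Theorem \ref{main}. Let $X$ and $Y$ be smooth projective varieties of dimension $n\geq 3$ with $H^1(\cO)=0$. Suppose that they are connected by flips, flops and inverse flips through $\Q$-factorial terminal varieties, and fix arbitrary polarizations on both. Then every moduli space of $\mu$-stable sheaves on $Y$ is an open subscheme of a moduli space of $\mu$-stable vector bundles on $X$. Applying this to ideal sheaves of points, we obtain $Y$ itself as a connected component (Corollary \ref{comp}). The hypothesis on flips and flops holds for any two birational smooth minimal models. On a fixed smooth variety, Fantechi and Mir\'o-Roig \cite{FM} showed that syzygy bundles give open embeddings between spaces of simple bundles. We need a version of this in which the syzygies are taken on a different, possibly singular, model.

The second application is Theorem \ref{CY}. If $X$ and $Y$ are birational Calabi--Yau threefolds, then the universal bundle can be chosen to induce an equivalence $D(Y)\to D(X)$. This is an analogue, for birational partners, of Huybrechts' theorem that the nontrivial Fourier--Mukai partners of a K3 surface are moduli spaces of $\mu$-stable bundles \cite{Huy}.

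Let us also say what is not proved. We assume that $Y$ exists, and we do not treat divisorial contractions or varieties with $H^1(\cO)\neq0$. The moduli space containing $Y$ may have other connected components. For $n\geq4$ we make no claim about derived equivalence.

\section{Review of slope stability on birational models}

In this section we fix notation and collect estimates for spaces of sections. We work over $\C$. Throughout the paper $Y$ is a smooth projective variety of dimension $n\geq3$ with $H^1(Y,\cO_Y)=0$.

A \emph{model} is a $\Q$-factorial terminal projective variety $W$ together with a birational map $W\dashrightarrow Y$ which is an isomorphism in codimension one. A model is smooth in codimension two, is Cohen--Macaulay and has rational singularities \cite{KM}. In particular $H^1(\cO_W)=0$. The group $\Cl(W)=\Pic(Y)$ is finitely generated, and
\[
N:=\Pic(Y)\otimes\R=N^1(W)_\R .
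\]
The pseudoeffective cone $\Eff\subset N$ does not depend on the model. Let $\cP\subset N^*$ be the open cone of linear forms which are positive on $\Eff\setminus\{0\}$. If $a\in\cP$, then the effective Weil divisors with bounded $a$-degree have only finitely many classes in $N$.

For a coherent sheaf $E$ on $W$ and $a\in\cP$ we write $a(E)=a(c_1(E))$ and $\mu_a(E)=a(E)/\rk E$. A torsion free sheaf $E$ is \emph{$a$-stable} if $\mu_a(F)<\mu_a(E)$ for all $F\subset E$ with $0<\rk F<\rk E$. Thus $\mu_H$-stability is stability for the form $H^{n-1}$. Stability can be tested outside a closed subset of codimension two, so it can be compared on different models.

If $G$ is globally generated, then $c_1(G)$ is effective. If $F\subset G$ have the same rank, then $c_1(G)-c_1(F)$ is effective. Let $L$ be very ample, write $E(m)=E\otimes\cO(mL)$, and let $\fS$ be a bounded set of torsion free sheaves. There is an integer $t$ such that each $E\in\fS$ embeds in $\cO(t)^{\oplus \rk E}$. Consequently
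\begin{equation}\label{eff}
(\rk F)\,tL-c_1(F)\ \text{ is effective for all } F\subset E\in\fS .
\end{equation}
We use freely that kernels, images, torsion subsheaves, Tor sheaves and direct images formed from bounded families are bounded. This follows from generic flatness and noetherian induction.

The next lemma is a uniform version of the openness of stability (compare \cite{GKP}).

\begin{lem}\label{open}
Let $b\in\cP$ and let $\fS$ be a bounded set of $b$-stable sheaves. Then all members of $\fS$ are $b'$-stable for every $b'$ in a neighbourhood of $b$.
\end{lem}

\begin{proof}
Let $F\subset E\in\fS$ with $0<\rk F<\rk E$. By (\ref{eff}) the class $\xi=\frac{\rk F}{\rk E}c_1(E)-c_1(F)$ is $B+u$, where $B$ is an effective Weil divisor and $u$ lies in a finite set. For $b'$ near $b$ we have $b'(B)\geq b(B)/2$ and $|b'(u)|\leq C$ with a fixed $C$. Hence $b'(\xi)>0$ if $b(B)>2C$. Only finitely many classes $\xi$ remain, and they satisfy $b(\xi)>0$.
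\end{proof}

For an ample class $L\in N$ on $W$ we put
\[
d_L(D)=\frac{L^{n-1}D}{L^n}.
\]
Suppose now that $L$ is very ample. We write $d=d_L$, we denote by $\mu^+$ the maximal Harder--Narasimhan slope for $\mu_d$, and we put
\[
\kappa=\frac{L^n}{n!},\qquad \gamma=\frac{n-1}{2}+\frac{1-g}{L^n},
\]
where $g$ is the genus of a curve cut out by $n-1$ general members of $|L|$.

\begin{lem}\label{sec}
Let $G$ be torsion free and let $x\geq\max\{0,\mu^+(G)\}$.

$(1)$ $h^0(G)\leq\kappa\rk(G)\,(x+c)^n$, where $c$ depends only on $W$, $L$ and an upper bound for $\rk G$.

$(2)$ If $G$ is globally generated and $e=L^n d(G)$, then
\[
h^0(G)-\rk G\leq (x+1)(e+1)^{n-2}e .
\]

$(3)$ Fix $r$, $t$ and $C$. For $F\subset\cO(t)^{\oplus r}$ of rank $k$ with $d(F)\geq -C$, and $m\geq1$, we have
\[
h^0(F(m))\leq\kappa\bigl(km^n+n(d(F)+k\gamma)m^{n-1}\bigr)+O(m^{n-2})
\]
uniformly in $F$. Equality holds if $F$ ranges over a bounded set.
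\end{lem}

\begin{proof}
The first assertion is the Le Potier--Simpson estimate \cite[Theorem 3.3.1]{HL}.

Restrict successively to general members of $|L|$, ending with a smooth curve $C_0$. The restrictions of $G$ are torsion free, and the restriction sequences give
\begin{equation}\label{curve}
h^0(G)\leq\sum_{j_1,\dots,j_{n-1}\geq0}h^0\bigl(G|_{C_0}(-j_1-\dots-j_{n-1})\bigr).
\end{equation}
We may impose $j_1\leq x$ in this sum, because $H^0(G(-j))=0$ for $j>x$.

In $(2)$ the bundle $G|_{C_0}$ contains $\cO^{\oplus\rk G}$ with cokernel of length $e$. Hence $h^0(G|_{C_0})\leq\rk G+e$, and $h^0(G|_{C_0}(-j))\leq e$ for $j\geq1$. The latter number vanishes for $j>e$, since all quotients of $G|_{C_0}$ have nonnegative degree. So at most $(x+1)(e+1)^{n-2}$ terms of (\ref{curve}) are nonzero, and $(2)$ follows.

In $(3)$ all Harder--Narasimhan slopes of $F|_{C_0}$ lie in a fixed interval. Hence $h^0(F|_{C_0}(i))$ is zero for $i<-c'$, is equal to $kL^ni+L^nd(F)+k(1-g)$ for $i>c'$, and is bounded in between, for a fixed $c'$. Applying (\ref{curve}) to $F(m)$ we get the upper bound
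\[
kL^n\binom{m+n-1}{n}+\bigl(L^nd(F)+k(1-g)\bigr)\binom{m+n-1}{n-1}+O(m^{n-2}),
\]
which is the stated one. These are also the two leading terms of $\chi(F(m))$, whose $(n-1)$-st difference is $\chi(F|_{C_0}(m))$. This gives the last assertion.
\end{proof}

\section{Review of small contractions}

In this section we recall what we need about flips and flops and about intersection numbers of nef classes.

\begin{dfn}
Two models $W$ and $W'$ are \emph{adjacent} if the map $W\dashrightarrow W'$ factors as $W\to Z\leftarrow W'$, where $Z$ is a normal projective variety and both arrows are birational morphisms contracting no divisor. We allow $W=Z=W'$. A model is \emph{connected to $Y$} if it is joined to $Y$ by a finite chain of adjacent models.
\end{dfn}

Flips, flops and inverse flips between $\Q$-factorial terminal projective varieties give adjacent models.

\begin{thm}[{\cite[Theorem 1]{Kaw2}}]\label{flops}
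A birational map between $\Q$-factorial terminal projective varieties with nef canonical divisors is a composition of flops between such varieties.
\end{thm}

\begin{thm}[{\cite[Theorem 1]{RS}}]\label{GL}
Let $Z$ be a normal projective variety of dimension at least three, and let $Z'$ be a general member of a very ample linear system. Then $\Cl(Z)\to\Cl(Z')$ is injective.
\end{thm}

\begin{thm}[{\cite[Theorem D]{BFJ}}]\label{KT}
Nef and big real classes $H$ and $L$ on an $n$-dimensional projective variety satisfy $(H^{n-1}L)^n\geq(H^n)^{n-1}L^n$. Equality holds only if $H$ and $L$ are proportional.
\end{thm}

\begin{lem}\label{wall}
Let $f:W\to Z$ be a birational morphism from a model to a normal projective variety which contracts no divisor. Let $P$ be the pull-back of an ample divisor. Then $P^{n-1}\in\cP$, and the bilinear form $P^{n-2}DD'$ on $N$ is nondegenerate.
\end{lem}

\begin{proof}
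The images of the exceptional locus and of the singular locus of $W$ have dimension at most $n-3$. After replacing $P$ by a multiple, a very general surface $S$ cut out by $n-2$ members of $|P|$ is smooth and maps isomorphically to a surface in $Z$. The Kawamata--Viehweg theorem gives $H^i(\cO_W(-kP))=0$ for $i<n$ and $k>0$. By the Koszul complex $H^1(\cO_S)=0$, so numerically trivial divisors on $S$ are torsion. Since $\Cl(W)=\Cl(Z)$, Theorem \ref{GL} shows that $N\to N^1(S)_\R$ is injective.

There are only countably many classes of effective Weil divisors, and $S$ is very general. Hence this map sends $\Eff$ into the pseudoeffective cone of $S$. As $P|_S$ is ample, we get $P^{n-1}\in\cP$. By the Hodge index theorem the intersection form of $S$ is nondegenerate on any subspace containing an ample class. This gives the second assertion.
\end{proof}

Taking $Z=W$, we see that $H^{n-1}\in\cP$ for rational ample $H$. The same holds for real ample $H$, because $H-H_0$ is ample for some rational ample $H_0$.

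\section{Stability of syzygy sheaves}

In this section we prove Theorem \ref{stab} and then show that it can be iterated along a path of polarizations.

Fix a model $W$, a very ample divisor $L$, a bounded set $\fS$ of nonzero torsion free sheaves and a constant $C>0$. We keep the notation $d,\kappa,\gamma$ of Section 2. The integer $m$ is always sufficiently large, and the constants in $O(\cdot)$ are independent of $m$, of $E\in\fS$ and of the subsheaves considered. Put $V=H^0(E(m))$ and $M=M_{E(m)}$, so that
\[
0\to M\to V\otimes\cO_W\to E(m)\to0
\]
is exact. For a subsheaf $S\subset M$ we define
\begin{equation}\label{delta}
\delta(S)=-d(S)-\frac{\rk S}{\kappa m^{n-1}} .
\end{equation}

Suppose that $S$ is saturated in $M$. Then $Q=(V\otimes\cO_W)/S$ is torsion free and globally generated. It maps onto $E(m)$, and the composition $V\to H^0(Q)\to H^0(E(m))$ is the identity. Let $Q^+\subset Q$ be the part of the Harder--Narasimhan filtration for $\mu_d$ with slopes $>m/2$, and put $Q^-=Q/Q^+$. Let $k=\rk Q^+$, and let $x_1,\dots,x_k$ be the slopes of $Q^+$, each repeated according to the rank of its factor. Let $k'$ be the rank of the image of $Q^+$ in $E(m)$. We put
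\[
V^+=V\cap H^0(Q^+),\qquad \Theta=\sum_{i=1}^k|x_i-m|+d(Q^-)\geq0 .
\]
Since $\rk S=\dim V-\rk Q$, we have
\begin{equation}\label{rank}
\rk S\leq\dim V^++\bigl(h^0(Q^-)-\rk Q^-\bigr).
\end{equation}

\begin{lem}\label{structure}
If $S\subset M$ is saturated and $-d(S)\leq Cm$, then
\[
\Theta\leq2\delta(S)+O(1)\quad\text{and}\quad (k-k')m\leq3\delta(S)+O(1).
\]
In particular $\delta(S)$ is bounded below.
\end{lem}

\begin{proof}
All slopes of $Q$ are nonnegative, and $d(Q)=-d(S)\leq Cm$. Choose $0<\eta<1/2$ depending only on $C$, $n$ and $L^n$, and let $G$ be the Harder--Narasimhan quotient of $Q$ with slopes $\leq\eta m$. If $\eta$ is small enough, Lemma \ref{sec} (2) gives $h^0(G)-\rk G\leq\frac12\kappa m^{n-1}d(G)$. The other factors of $Q$ have total rank at most $C/\eta$, so Lemma \ref{sec} (1) applies to them with a uniform constant. Since $x^n\leq\frac12m^{n-1}x$ for $0\leq x\leq m/2$, we obtain
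\begin{equation}\label{low}
h^0(Q^-)-\rk Q^-\leq\tfrac12\kappa m^{n-1}d(Q^-)+O(m^{n-1}).
\end{equation}

For any $Q'\subset Q$, the space $V\cap H^0(Q')$ injects into $H^0(I)$, where $I\subset E(m)$ is the image of $Q'$. By Lemma \ref{sec} (1) we have $h^0(I)\leq\kappa\rk(I)m^n+O(m^{n-1})$. Apply this to the part of $Q^+$ with slopes $>m$, and apply Lemma \ref{sec} (1) to the remaining factors of $Q^+$. This gives the first inequality below. Taking $Q'=Q^+$ gives the second.
\begin{align}
\dim V^+&\leq\kappa\sum_i\min\{x_i,m\}^n+O(m^{n-1}),\label{high1}\\
\dim V^+&\leq\kappa k'm^n+O(m^{n-1}).\label{high2}
\end{align}

For $x>m/2$ we have $x-\min\{x,m\}^n/m^{n-1}\geq|x-m|/2$. Hence (\ref{rank}), (\ref{low}) and (\ref{high1}) give $\delta(S)\geq\Theta/2-O(1)$. Using (\ref{high2}) instead, we get
\[
\delta(S)\geq\sum_ix_i-k'm-O(1)\geq(k-k')m-\Theta-O(1).
\]
The two assertions follow.
\end{proof}

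In the next lemma it is essential that the constant $1/10$ does not depend on the rank of $E$.

\begin{lem}\label{deviation}
Let $a\in N^*$ satisfy $a(L)=1$ and $|a-d|\leq d/10$ on $\Eff$. Then every subsheaf $S\subset M$ with $-d(S)\leq Cm$ satisfies
\[
|a(S)-d(S)|\leq\tfrac45\delta(S)+O(1).
\]
\end{lem}

\begin{proof}
Assume first that $\rk E=1$ and that $S$ is saturated. Then $k'\leq1$. Recall that $c_1(S)=-c_1(Q)$, and that $c_1(Q)$ and $c_1(Q^-)$ are effective.

If $k=0$, then $|a(Q)-d(Q)|\leq\Theta/10$. If $k=k'=1$, then $Q^+$ embeds in $E(m)$. So $c_1(Q^+)=mL+c_1(E)-B$ with $B$ effective and $d(B)\leq|x_1-m|+O(1)$. Since $a(L)=d(L)$, we get $|a(Q)-d(Q)|\leq\Theta/10+O(1)$. In both cases Lemma \ref{structure} gives the claim. In the remaining case $k>k'$, we have $k\leq2(k-k')$. Then Lemma \ref{structure} gives
\[
d(Q)\leq km+\Theta\leq8\delta(S)+O(1),
\]
and the claim follows from $|a(Q)-d(Q)|\leq d(Q)/10$.

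If $S$ is not saturated, let $S'$ be its saturation. Then $B=c_1(S')-c_1(S)$ is effective, $\delta(S)=\delta(S')+d(B)$ and $|a(B)-d(B)|\leq d(B)/10$. So the claim holds for all subsheaves when $\rk E=1$.

In general intersect $E\subset\cO(t)^{\oplus r}$, where $r=\rk E$, with the standard flag. We get a filtration $E_\bullet$ whose factors are torsion free of rank one and form a bounded set. For large $m$ the sheaves $M_{E_i(m)}$ filter $M$ with factors $M_{(E_i/E_{i-1})(m)}$. Let $S_i$ be the induced factors of $S$. Each $S_i$ lies in a trivial bundle, so $0\leq-d(S_i)\leq -d(S)\leq Cm$. The functions $a$, $d$ and $\delta$ are additive. Summing the rank one inequalities proves the lemma.
\end{proof}

\begin{thm}\label{stab}
Let $L$ be a very ample divisor on a model $W$, and put $d=d_L$. Let $a,b\in N^*$ satisfy
\[
a(L)=1,\qquad a+(n-1)b=nd,\qquad |a-d|\leq d/10\ \text{ on }\Eff .
\]
Let $\fS$ be a bounded set of $b$-stable sheaves. Then for all sufficiently large $m$, the sheaf $M_{E(m)}$ is $a$-stable for every $E\in\fS$.
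\end{thm}

\begin{proof}
The hypotheses imply $a,b\in\cP$. Put $r=\rk E$ and $\lambda=\rk M/a(E(m))$, so that $\mu_a(M)=-1/\lambda$. By Lemma \ref{sec} (3) and the relation $nd-a=(n-1)b$,
\begin{equation}\label{lambda}
\lambda=\kappa m^{n-1}+\kappa\bigl((n-1)\mu_b(E)+n\gamma\bigr)m^{n-2}+O(m^{n-3}).
\end{equation}
Suppose that $M$ is not $a$-stable. Then there is a saturated $S\subset M$ with
\begin{equation}\label{destab}
0<\rk S<\rk M,\qquad \rk S\geq\lambda\,a(Q).
\end{equation}
In particular $0\leq a(Q)\leq a(E(m))$. Thus $d(Q)\leq Cm$ for a constant $C$ depending only on $\fS$. By (\ref{lambda}), (\ref{destab}) and Lemma \ref{deviation},
\[
\delta(S)\leq d(Q)-a(Q)+O(1)\leq\tfrac45\delta(S)+O(1).
\]
Hence $\delta(S)$ is bounded. By Lemma \ref{structure}, $\Theta$ is bounded and $k=k'$ for large $m$. Therefore $Q^+\cong F(m)$ for a subsheaf $F\subset E$ of rank $k$, and both $d(F)$ and $d(Q^-)$ are bounded. By (\ref{eff}) and the effectivity of $c_1(Q^-)$, the classes $c_1(F)$ and $c_1(Q^-)$ lie in a finite subset of $N$ independent of $m$. Lemma \ref{sec} (2) with $x=d(Q^-)$ and (\ref{rank}) give
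\begin{equation}\label{rank2}
\rk S\leq h^0(F(m))+C'd(Q^-)
\end{equation}
for a constant $C'$.

Suppose that $k=0$. Then $d(Q)>0$ and $\frac{9}{10}\lambda d(Q)\leq\rk S\leq C'd(Q)$. This is impossible for large $m$.

Thus $k>0$. We have $a(Q)=km+a(F)+a(Q^-)$. Compare (\ref{destab}) with (\ref{rank2}), using (\ref{lambda}) and Lemma \ref{sec} (3). The terms of order $m^n$ and the terms containing $\gamma$ cancel, and we are left with
\[
(n-1)\bigl(b(F)-k\mu_b(E)\bigr)-a(Q^-)\geq-O(1/m).
\]
The left side takes only finitely many values, so it is nonnegative for large $m$. Since $E$ is $b$-stable and $a(Q^-)\geq0$, we must have $k=r$. The effective classes $c_1(E)-c_1(F)$ and $c_1(Q^-)$ must then vanish in $N$. Hence $a(Q)=a(E(m))$, and (\ref{destab}) gives $\rk S\geq\rk M$. This is a contradiction.
\end{proof}

\begin{dfn}
Let $a,b\in\cP$ and let $L$ be a real ample class on $W$. The triple $(b,L,a)$ is \emph{admissible on $W$} if
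\[
\frac{a}{a(L)}+(n-1)\frac{b}{b(L)}=nd_L,\qquad
\Bigl|\frac{a}{a(L)}-d_L\Bigr|<\frac{d_L}{10}\ \text{ on }\Eff\setminus\{0\}.
\]
\end{dfn}

This notion is unchanged when $a$, $b$ or $L$ is multiplied by a positive number. The triple $(H^{n-1},H,H^{n-1})$ is admissible for every ample $H$. We call it \emph{trivial}.

\begin{cor}\label{step}
Let $(b,L,a)$ be admissible on $W$, and let $\fS$ be a bounded set of $b$-stable sheaves. There is a very ample divisor $L'$ such that, for $m\gg0$, the sheaf $M_{E\otimes\cO(mL')}$ is $a$-stable for every $E\in\fS$.
\end{cor}

\begin{proof}
Take a rational ample class $L'$ close to $L$. Then $b'=(nd_{L'}-a/a(L'))/(n-1)$ is close to $b/b(L)$. By Lemma \ref{open} the members of $\fS$ are $b'$-stable. The triple $(b',L',a)$ is admissible, so Theorem \ref{stab} applies after rescaling.
\end{proof}

\begin{lem}\label{path}
Let $X$ be a model connected to $Y$. Let $H'$ and $H$ be ample on $Y$ and $X$ respectively. There are models $W_0=Y,W_1,\dots,W_s=X$, with consecutive ones adjacent, and forms $a_0=(H')^{n-1},a_1,\dots,a_s=H^{n-1}$, such that for each $i<s$ there is an admissible triple $(a_i,L_i,a_{i+1})$ on $W_i$.
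\end{lem}

\begin{proof}
We first move inside the ample cone of one model. The equation in the definition of admissibility says that $L$ is a critical point of
\[
\varphi_{a,b}(L)=\frac{L^n}{a(L)\,b(L)^{n-1}},
\]
which is a function on the projectivized ample cone. Let $H_0$ be a real ample class. For $a=b=H_0^{n-1}$ this function has a strict maximum at $H_0$, by Theorem \ref{KT}. Fix a small closed ball around $H_0$. If $H_1$ and $H_2$ are close enough to $H_0$, then for $b=H_1^{n-1}$ and $a=H_2^{n-1}$ the maximum on this ball is attained at an interior point $L$. The required inequality holds when the ball is small, because $d_{H_0}\in\cP$. Thus $(H_1^{n-1},L,H_2^{n-1})$ is admissible. By compactness of a segment, any two ample classes are joined by finitely many such steps.

Now let $W\to Z\leftarrow W'$ be adjacent, and let $P$ be the pull-back of an ample divisor on $Z$. The form $P^{n-1}$ is the same on $W$ and on $W'$, since it is the degree of Weil divisors on $Z$. It suffices to find on $W$ admissible triples $(H_1^{n-1},L,P^{n-1})$ and $(P^{n-1},L,H_2^{n-1})$ with $H_1$ and $H_2$ ample. Indeed we can then use a triple of the first kind on $W$, followed by one of the second kind on $W'$.

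Take $A$ ample on $W$, and put $L=P+\tau A$ with $\tau>0$ small. Solving the equation for $b$ when $a=P^{n-1}$, and for $a$ when $b=P^{n-1}$, we get positive multiples of
\[
\Bigl(P+\frac{n}{n-1}\tau A\Bigr)^{n-1}+O(\tau^2)\quad\text{and}\quad (P+n\tau A)^{n-1}+O(\tau^2)
\]
respectively. By Lemma \ref{wall} the map $D\mapsto D^{n-1}$ from $N$ to $N^*$ is a local diffeomorphism at $P$. So each of these forms is the $(n-1)$-st power of a class $P+\tau(cA+O(\tau))$ with $c>0$. Such a class is ample for small $\tau$. Finally $a/a(L)$ and $d_L$ both tend to $P^{n-1}/P^n\in\cP$ as $\tau\to0$, which gives the required inequality.
\end{proof}

The chain in Lemma \ref{path} is chosen without reference to any sheaf. Trivial triples can be inserted on each of its models.

\section{First application}

In this section we transport moduli spaces from one model to another and prove Theorem \ref{main}.

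Let $W$ and $W'$ be adjacent. Let $U$ be their common open subset, whose complements have codimension at least two. Fix a dense affine open subset $U_0\subset U$, with inclusion $\iota:U_0\to W'$. For a scheme $T$ of finite type and a coherent sheaf $\cE$ on $W\times T$, we define a sheaf on $W'\times T$ by
\begin{equation}\label{Sigma}
\Sigma(\cE)=\ker\bigl(\cO_{W'}\boxtimes \mathrm{pr}_{T*}\cE\longrightarrow(\iota\times1)_*(\cE|_{U_0\times T})\bigr),
\end{equation}
where the map is evaluation. If $T$ is a point and $E$ is torsion free and globally generated, we get an exact sequence on $W'$
\begin{equation}\label{seq}
0\to\Sigma(E)\to H^0(E)\otimes\cO_{W'}\to G_E\to0 .
\end{equation}
Here $G_E$ is torsion free, and so $\Sigma(E)$ is reflexive. Over $U$ this is the sequence defining $M_E$. In particular $\Sigma(E)$ is $a$-stable if and only if $M_E$ is. If $W'=W$, then $\Sigma(E)=M_E$ and $G_E=E$.

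Let $\Gamma\subset W'\times W$ be the closure of the graph, with its reduced structure. We denote the projections of $W'\times W$ by $p$ and $q$.

\begin{lem}\label{vanish}
Let $L$ be very ample on $W$ and let $\fS$ be a bounded set of torsion free sheaves on $W$. For $E\in\fS$ let $\tilde E$ be the quotient of $q^*E|_\Gamma$ by its torsion on $\Gamma$, and write $\tilde E(m)=\tilde E\otimes q^*\cO(m)$. For $m\gg0$ and all $E\in\fS$ we have $G_{E(m)}=Rp_*\tilde E(m)$ and
\[
\Ext^j(G_{E(m)},\cO_{W'})=0\qquad(j\leq2).
\]
\end{lem}

\begin{proof}
Apply relative Serre vanishing to the surjection $q^*E\to\tilde E$. For large $m$ the complex $Rp_*\tilde E(m)$ is a sheaf, and it is a quotient of $H^0(E(m))\otimes\cO_{W'}$. It is torsion free and agrees with $E(m)$ on $U$. Hence it is $G:=G_{E(m)}$.

Let $\omega$ be the dualizing sheaf of $W'$. Since $W'$ is Cohen--Macaulay, $R\mathcal Hom(\omega,\omega)=\cO_{W'}$. By duality and the projection formula,
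\[
\Ext^j(G,\cO_{W'})^*=H^{n-j}(G\otimes^{L}\omega)=H^{n-j}\bigl(W'\times W,\ \tilde E(m)\otimes^Lp^*\omega\bigr).
\]
Put $\mathcal T_l=\mathcal Tor_l(\tilde E,p^*\omega)$. These sheaves are supported on $\Gamma$. It is enough to show $H^{n-j+l}(\mathcal T_l(m))=0$ for $0\leq l\leq j\leq2$. For large $m$ this group is $H^0(W,(R^{n-j+l}q_*\mathcal T_l)(m))$.

Let $f:W'\to Z$ be the contraction in the definition of adjacency. For $w\in W$ the fibre $\Gamma_w$ is a closed subscheme of $W'$ supported in a fibre of $f$. The fibres of $f$ have dimension at most $n-2$. So only $R^{n-2}q_*(\tilde E\otimes p^*\omega)$ has to be considered. Moreover $R^{n-2}q_*$ is right exact and commutes with base change for sheaves on $\Gamma$, and $R^{n-2}f_*$ is right exact.

Locally over $W$ the sheaf $\tilde E$ is a quotient of a sum of copies of $\cO_\Gamma$. We are therefore reduced to showing $H^{n-2}(\omega|_{\Gamma_w})=0$ for all $w$. But $R^{n-2}f_*(\omega|_{\Gamma_w})$ is a quotient of $R^{n-2}f_*\omega$. This vanishes by the Grauert--Riemenschneider theorem, because $W'$ has rational singularities and $n-2>0$.
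\end{proof}

Below $R$ is an artinian local $\C$-algebra with residue field $\C$, and deformations are flat over $R$. The first part of the next lemma is, for vector bundles, essentially the argument of \cite{FM}.

\begin{lem}\label{deform}
Let $E$ be a globally generated sheaf on $W$ with no higher cohomology.

$(1)$ Assume that $\Ext^j(E,\cO_W)=0$ for $j\leq2$. Then $M_E$ determines $E$. Taking the kernel of evaluation gives a bijection between deformations of $E$ and deformations of $M_E$.

$(2)$ Assume that $E$ is reflexive and that $\Ext^j(G_E,\cO_{W'})=0$ for $j\leq2$. Then $\Sigma(E)$ determines $E$. To each deformation $M_R$ of $\Sigma(E)$ one can attach a deformation $\psi(M_R)$ of $E$ with $\Sigma(\psi(M_R))\cong M_R$. If $E_R$ is a deformation of $E$ such that $\Sigma(E_R)$ is flat and the natural map $\Sigma(E_R)\otimes_R\C\to\Sigma(E)$ is an isomorphism, then $\psi(\Sigma(E_R))\cong E_R$.
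\end{lem}

\begin{proof}
Put $V=H^0(E)$. In both cases we have a sequence $0\to M\to V\otimes\cO\to G\to0$ with $\Ext^j(G,\cO)=0$ for $j\leq2$. Since $H^1(\cO)=0$, it follows that
\[
\Hom(M,\cO)=V^*,\qquad\Ext^1(M,\cO)=0 .
\]
Thus $M$ determines $G$. Let $M_R$ be a deformation of $M$. By induction on the length, $\Ext^1(M_R,\cO\otimes K)=0$ for each finite $R$-module $K$. So $K\mapsto\Hom(M_R,\cO\otimes K)$ is exact. Hence $\Hom(M_R,\cO\otimes R)$ is a free $R$-module with reduction $V^*$. Let $V_R$ be its dual. The canonical map $M_R\to V_R\otimes\cO$ reduces to the given inclusion. By the local criterion of flatness we obtain an exact sequence
\begin{equation}\label{canon}
0\to M_R\to V_R\otimes\cO\to G_R\to0
\end{equation}
in which $G_R$ is a deformation of $G$.

In $(1)$ we have $G=E$. The module $H^0(G_R)$ is free with reduction $V$, so $V_R=H^0(G_R)$. Conversely the evaluation sequence of a deformation of $E$ is the sequence (\ref{canon}) of its kernel, by Nakayama's lemma. This proves $(1)$.

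In $(2)$ let $u:U\to W$ be the inclusion. Since $E$ is reflexive, $E=u_*(G|_U)$, so $M$ determines $E$. Consider the left exact functor $\mathcal F(K)=u_*(G_R|_U\otimes_RK)$ on finite $R$-modules. The natural map $(V_R\otimes_RK)\otimes\cO_W\to\mathcal F(K)$ is surjective for $K=\C$, and hence for all $K$ by induction on the length. Therefore $\mathcal F$ is exact. It follows that $\psi(M_R):=\mathcal F(R)$ is coherent and flat over $R$, with reduction $\mathcal F(\C)=E$. As before $V_R=H^0(\psi(M_R))$. The sheaf $G_R$ is an iterated extension of copies of the torsion free sheaf $G$, so it embeds in $\iota_*(G_R|_{U_0})$. Now (\ref{canon}) shows that $M_R=\Sigma(\psi(M_R))$.

Finally let $E_R$ be as in the last assertion. By Nakayama's lemma the inclusion $\Sigma(E_R)\subset H^0(E_R)\otimes\cO$ is the one in (\ref{canon}). Its cokernel on $U$ is $E_R|_U$. Since $E_R$ is an iterated extension of copies of the reflexive sheaf $E$, we have $u_*(E_R|_U)=E_R$.
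\end{proof}

It is not automatic that $\Sigma$ preserves flatness, because the sheaves on singular models need not be locally free. We avoid this difficulty by treating the whole composition at once.

\begin{lem}\label{flat}
Let $W_0=Y,W_1,\dots,W_s$ be models with consecutive ones adjacent, and use one affine open set $U_0$ for all of them. Let $\fB$ be a bounded set of vector bundles on $Y$. There are ample line bundles $A_j$ on $W_j$ with the following property.

Let $i\leq s$, and for $j<i$ let $\Lambda_j$ be a line bundle on $W_j$ such that $\Lambda_j\otimes A_j^{-1}$ is nef. Let $\cE_0$ be a vector bundle on $Y\times T$ whose closed fibres belong to $\fB$, and put $\cE_{j+1}=\Sigma(\cE_j\otimes\Lambda_j)$. Then $\cE_i$ is flat over $T$, and its formation commutes with base change.
\end{lem}

\begin{proof}
Put $\Pi_i=W_i\times\dots\times W_0$, and let $\Pi_{-1}$ be a point. Let $\pi_i$ be the projection $\Pi_i\to W_i$. Define
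\[
\epsilon_i:U_0\times\Pi_{i-1}\to\Pi_{i+1},\qquad(x,z)\mapsto(x,x,z).
\]
We define ideal sheaves $\cJ_i$ on $\Pi_i$ by $\cJ_0=\cO_Y$ and
\begin{equation}\label{J}
\cJ_{i+1}=\ker\bigl(\cO_{W_{i+1}}\boxtimes\cJ_i\to\epsilon_{i*}(\cJ_i|_{U_0\times\Pi_{i-1}})\bigr).
\end{equation}
They do not depend on $\cE_0$ or on the $\Lambda_j$. Omitting pull-backs to $\Pi_i\times T$, we claim that
\begin{equation}\label{formula}
\cE_i=(\pi_i\times1)_*\bigl(\cJ_i\otimes\Lambda_{i-1}\otimes\dots\otimes\Lambda_0\otimes\cE_0\bigr).
\end{equation}
This is clear for $i=0$. Assume it for $i$. Pull (\ref{J}) back to $\Pi_{i+1}\times T$, tensor with the vector bundle $\Lambda_i\otimes\dots\otimes\Lambda_0\otimes\cE_0$, and push forward to $W_{i+1}\times T$. These operations preserve kernels. By flat base change the resulting map is the map in (\ref{Sigma}) for $\cE_i\otimes\Lambda_i$. This proves the claim.

Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz} says that a coherent sheaf on a projective scheme has a twist by an ample line bundle all of whose further nef twists have no higher cohomology. Each $B\in\fB$ has a left resolution whose $l$-th term is a sum of copies of a line bundle $B_l$ independent of $B$. The resolution is locally split, so it stays exact after tensoring with $\cJ_i$. Apply Fujita's theorem to the finitely many sheaves $\cJ_i\otimes B_l$ with $i\leq s$ and $l\leq\dim\Pi_s$. We find $A_0,\dots,A_s$ such that
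\[
H^k\bigl(\Pi_i,\ \cJ_i\otimes A_i^{\otimes e}\otimes\Lambda_{i-1}\otimes\dots\otimes\Lambda_0\otimes B\bigr)=0
\]
for all $k>0$, $e\geq1$, $B\in\fB$ and all $\Lambda_j$ as in the statement. Taking $e$ large, we get
\[
R^k\pi_{i*}(\cJ_i\otimes\Lambda_{i-1}\otimes\dots\otimes\Lambda_0\otimes B)=0\qquad(k>0).
\]
The sheaf which is pushed forward in (\ref{formula}) is flat over $T$. Its derived direct image commutes with derived base change in $T$, and we have just shown that its derived restriction to each closed fibre is a sheaf. Hence it is a sheaf flat over $T$ \cite[Lemma 3.31]{Huy2}, and it commutes with base change.
\end{proof}

For an ample divisor $H$ on $X$, let $\cM_H(X)$ be the disjoint union of the moduli schemes of Gieseker semistable sheaves over all Hilbert polynomials. At a stable sheaf its completed local ring pro-represents the deformation functor \cite[Theorem 4.5.1]{HL}.

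\begin{thm}\label{main}
Let $Y$ be a smooth projective variety of dimension $n\geq3$ with $H^1(\cO_Y)=0$, and let $X$ be a smooth model connected to $Y$. Let $H'$ and $H$ be ample divisors on $Y$ and $X$. Let $\cM\subset\cM_{H'}(Y)$ be an open subscheme of finite type consisting of $\mu_{H'}$-stable torsion free sheaves. Then there is an open immersion
\[
\cM\hookrightarrow\cM_H(X)
\]
whose image consists of $\mu_H$-stable vector bundles. If $\cM$ has a universal sheaf, then the image has a universal bundle.
\end{thm}

\begin{proof}
We first reduce to vector bundles on $Y$. The sheaves $E$ in $\cM$ form a bounded set. Apply Corollary \ref{step} to the trivial triple of $H'$, and Lemma \ref{vanish} with $W'=W=Y$. We get a line bundle $\Lambda$ such that each $M_{E\otimes\Lambda}$ is $\mu_{H'}$-stable and each $E\otimes\Lambda$ satisfies the hypotheses of Lemma \ref{deform} (1). The construction $E\mapsto M_{E\otimes\Lambda}$ works in flat families, so it defines a morphism $\cM\to\cM_{H'}(Y)$. By Lemma \ref{deform} (1) this morphism is injective on closed points and \'etale. Hence it is an open immersion. On a smooth variety of dimension $n$ an $n$-th syzygy is locally free. After repeating this step $n$ times we may assume that $\cM$ consists of vector bundles. Let $\fB$ be the set of these bundles.

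Choose $W_i$ and $a_i$ as in Lemma \ref{path}, with $n$ trivial triples on $X$ added at the end. Next choose the $A_j$ as in Lemma \ref{flat}. We now choose $\Lambda_0,\Lambda_1,\dots$ in this order, and for $E_0\in\fB$ we put
\[
E_{i+1}=\Sigma(E_i\otimes\Lambda_i).
\]
Suppose that the $E_i$ form a bounded set of reflexive $a_i$-stable sheaves on $W_i$. Let $\Lambda_i$ be a large multiple of the very ample divisor given by Corollary \ref{step}. By that corollary and Lemma \ref{vanish}, we can arrange the following for all $E_0\in\fB$.
\begin{itemize}
\item $\Lambda_i\otimes A_i^{-1}$ is nef.
\item $E_i\otimes\Lambda_i$ is globally generated and has no higher cohomology.
\item The conclusions of Lemma \ref{vanish} hold for $E_i\otimes\Lambda_i$.
\item $M_{E_i\otimes\Lambda_i}$ is $a_{i+1}$-stable.
\end{itemize}
By (\ref{seq}) the sheaves $E_{i+1}$ on $W_{i+1}$ are reflexive and $a_{i+1}$-stable. They form a bounded set by Lemma \ref{flat}. So the induction continues. The sheaves $E_s$ on $X$ are $\mu_H$-stable, and they are locally free because of the last $n$ steps.

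By Lemma \ref{flat} the rule $\cE_0\mapsto\cE_s$ sends flat families to flat families, compatibly with base change. It also commutes with twists by line bundles from the base. Hence it defines a morphism $\cM\to\cM_H(X)$. By Lemma \ref{deform} (2) the sheaf $E_{i+1}$ determines $E_i$, so this morphism is injective on closed points.

Now take $T=\mathrm{Spec}\,R$. Applying $\psi$ and untwisting $s$ times, we see that every deformation of $E_s$ comes from a deformation of $E_0$. On the other hand, if $\cE_0$ is a deformation of $E_0$, then Lemma \ref{flat} shows that each $\cE_i$ is a deformation of $E_i$. The last assertion of Lemma \ref{deform} (2) then recovers $\cE_i$ from $\cE_{i+1}$. Thus the map of deformation functors is bijective. The morphism is \'etale and injective, and therefore an open immersion. A universal sheaf on $Y\times\cM$ is sent to a universal bundle on $X\times\cM$.
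\end{proof}

For $X=Y$ the theorem says that every moduli space of $\mu$-stable sheaves for one polarization also occurs, as an open subscheme, for any other polarization.

\begin{cor}\label{comp}
Let $X$ and $Y$ be smooth projective varieties of dimension at least three with $H^1(\cO_Y)=0$. Assume one of the following.

$(1)$ $X$ and $Y$ are connected by flips, flops and inverse flips through $\Q$-factorial terminal projective varieties.

$(2)$ $X$ and $Y$ are birational, and $K_X$ and $K_Y$ are nef.

\noindent
Then for every ample divisor $H$ on $X$ there is a vector bundle $\cE$ on $X\times Y$ such that each $\cE_y$ is $\mu_H$-stable, and $y\mapsto\cE_y$ is an isomorphism of schemes from $Y$ onto a connected component of $\cM_H(X)$.
\end{cor}

\begin{proof}
By Theorem \ref{flops}, $(2)$ implies $(1)$. The ideal sheaf $I_y=M_{\cO_y}$ has rank one, so it is $\mu_{H'}$-stable for any ample $H'$. We have $\Ext^j(\cO_y,\cO_Y)=0$ for $j\leq2$. By Lemma \ref{deform} (1) the ideal sheaf of the diagonal defines an open immersion $Y\to\cM_{H'}(Y)$. Apply Theorem \ref{main} to its image. Since $Y$ is projective and connected, its image in $\cM_H(X)$ is a connected component.
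\end{proof}

\section{Second application}

In this section we show that on Calabi--Yau threefolds each step of the above construction is a derived equivalence. By a \emph{Calabi--Yau threefold} we mean a smooth projective threefold with trivial canonical bundle and $H^1(\cO)=0$.

On such a threefold $\cO$ is a spherical object. By \cite{ST} the twist $T_{\cO}$, which sends $E$ to the cone of $R\Gamma(E)\otimes\cO\to E$, is an autoequivalence. If $E$ is globally generated and has no higher cohomology, then
\begin{equation}\label{twist}
M_E=T_{\cO}(E)[-1].
\end{equation}

Let $W\to Z\xleftarrow{f}W'$ be a flop of Calabi--Yau threefolds. By \cite[Section 4]{Bri} there is an equivalence $\Phi:D(W)\to D(W')$ which commutes with the derived direct images to $Z$. Each $\Phi(\cO_w)$ has cohomology only in degrees $-1$ and $0$, and $f_*\mathcal H^{-1}(\Phi(\cO_w))=0$ \cite[Lemma 3.2]{Bri}. By \cite[Proposition 4.2]{Che} the kernel of $\Phi$ is the structure sheaf of $F=W'\times_ZW$.

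\begin{lem}\label{graph}
The scheme $F$ is equal to the graph $\Gamma$.
\end{lem}

\begin{proof}
For a point $(x,w)\in W'\times W$, adjunction and Serre duality give
\[
\Ext^k(\cO_F,\cO_{(x,w)})=\Ext^k(\Phi(\cO_w),\cO_x)=\Ext^{3-k}(\cO_x,\Phi(\cO_w))^*.
\]
This vanishes for $k\geq5$ for degree reasons. For $k=4$ it is dual to $\Hom(\cO_x,\mathcal H^{-1}(\Phi(\cO_w)))$, which is zero because $f_*\mathcal H^{-1}(\Phi(\cO_w))=0$. Thus $\cO_F$ has projective dimension at most three on a smooth sixfold. By the Auslander--Buchsbaum formula all its associated subvarieties have dimension at least three. Outside a finite subset of $Z$ the scheme $F$ is the graph, and the fibres over that subset have dimension at most two. Hence $F$ is integral and equals $\Gamma$.
\end{proof}

\begin{thm}\label{CY}
Let $X$ and $Y$ be birational Calabi--Yau threefolds, and let $H$ be ample on $X$. The bundle $\cE$ in Corollary \ref{comp} can be chosen so that the Fourier--Mukai functor $\Phi_{\cE}:D(Y)\to D(X)$ is an equivalence.
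\end{thm}

\begin{proof}
By Theorem \ref{flops} the threefolds are connected by flops. Threefold flops preserve smoothness \cite{Kol}, so all the intermediate models are Calabi--Yau threefolds. In the proof of Theorem \ref{main}, insert three trivial triples on each model before leaving it. Then $E_i$ is locally free whenever $W_i\dashrightarrow W_{i+1}$ is a flop.

By (\ref{twist}), a step which does not change the model is induced by an equivalence of the form $T_{\cO}(-\otimes\Lambda)[-1]$. This includes the first step $\cO_y\mapsto I_y$. At a flop put $E=E_i\otimes\Lambda_i$. Since $E$ is locally free, Lemmas \ref{vanish} and \ref{graph} give $G_E=\Phi(E)$. Hence $R\Gamma(G_E)=R\Gamma(E)=H^0(E)$, and (\ref{seq}) shows that
\[
E_{i+1}=T_{\cO}\bigl(\Phi(E_i\otimes\Lambda_i)\bigr)[-1].
\]
Composing all the steps, we get a Fourier--Mukai equivalence $\Psi$ with $\Psi(\cO_y)\cong\cE_y$ for all $y\in Y$. Its kernel is a sheaf flat over $Y$ \cite[Lemma 3.31]{Huy2}, with the same stable fibres as $\cE$. Since $Y$ is reduced, it differs from $\cE$ by a line bundle pulled back from $Y$. Hence $\Phi_\cE$ is an equivalence.
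\end{proof}

\end{document}
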